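\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}

\title{Modulational Instability of All Periodic and Finite-Gap Solutions of the Focusing Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every nonzero smooth spatially periodic solution of the focusing cubic Schr\"odinger equation, and every finite-gap solution of any genus, is exponentially unstable to perturbations of arbitrarily long wavelength. More precisely, every non-real band of the Lax spectrum carries growing modes. We compute the exact growth rate of the linearized flow on $L^2(\R)$ and show that it never exceeds the rate of the plane wave with the same mean intensity. We also obtain nonlinear instability, and generic ellipticity of the Whitham system in every genus. For the sine-Gordon equation the same method gives a complete classification: a periodic or finite-gap solution is free of exponential instability if and only if it is the vacuum or a subluminal multiphase kink train.
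\end{abstract}

\section{Introduction}

A uniform wave train in a focusing medium breaks up under small disturbances of long wavelength. This is the modulational, or Benjamin--Feir, instability \cite{BF}. Its standard model in deep water, optical fibers and plasmas is the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
i\psi_t+\psi_{xx}+2|\psi|^2\psi=0,\qquad x,t\in\R .
\end{equation}
Besides plane waves, \eqref{nls} has quasi-periodic wave trains with any number of phases, the finite-gap solutions \cite{BBEIM}. A general spatially periodic solution has infinitely many phases. We ask whether any of these solutions is stable. Thus we study the solution operator $S(t)$ on $L^2(\R)$ of the linearized equation
\begin{equation}\label{lin}
i\varphi_t+\varphi_{xx}+4|\psi|^2\varphi+2\psi^2\bar\varphi=0 .
\end{equation}

For the elliptic solutions, which have genus one, the answer is known. Their instability was predicted by Rowlands \cite{R}, studied for various subfamilies in \cite{GH,IL,GLT}, and established for the whole family by Deconinck and Segal \cite{DS}; see also \cite{DU}. In genus two, Pelinovsky \cite{P} treated two families of double-periodic solutions numerically. He observed that they are unstable, that the instability comes from the non-real bands of the Lax spectrum (in our normalization), and that the rates are smaller than for the plane wave of the same amplitude. He left the other double-periodic solutions of genus two and higher for further work. The situation for the sine-Gordon equation is similar. Its traveling waves have been classified \cite{JMMP,DMS}, and Ercolani, Forest and McLaughlin \cite{EFM1} analyzed the modulation equations for two phases, finding kink-kink trains to be stable and the other types unstable. We know of no corresponding theorem in general genus for either equation.

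Two general approaches are available. The first is Whitham's modulation theory \cite{W}, put in multiphase form in \cite{FFM} and applied to \eqref{nls} by Forest and Lee \cite{FL}. It expresses the characteristic speeds through the quasimomentum and quasienergy differentials $dp$ and $dq$, and predicts instability when a speed is not real. The second uses squared eigenfunctions of the Lax pair. A point of the Lax spectrum $\Sigma=\{\Im p=0\}$ gives solutions of \eqref{lin} that are bounded in $x$ and grow at the rate $2|\Im q|$; see \cite{EFM2,LM,UD}. Real points of $\Sigma$ give no growth. In both approaches the difficulty is to show that a quantity defined by hyperelliptic integrals is not accidentally real. Such accidents do occur: already in genus one, a curve of unstable spectrum can be tangent to the imaginary axis at the origin \cite{CPW}. A second difficulty, noted by Upsal and Deconinck \cite{UD}, is to know that the squared eigenfunctions account for all of the growth.

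Our purpose is to remove both difficulties. For every nonzero smooth periodic solution and every finite-gap solution of \eqref{nls} we prove that
\begin{equation}\label{main}
0<\lim_{t\to\infty}\frac1t\log\|S(t)\|=2\sup_\Sigma|\Im q|\le 2m ,
\end{equation}
where $m$ is the mean of $|\psi|^2$ (Theorems \ref{t:rate} and \ref{t:bands}). Plane waves attain the upper bound. No smallness, symmetry or genericity is assumed, and periodic solutions may have infinite genus or singular spectral curves. Every non-real band is unstable, the unstable modes include arbitrarily long waves, and the instability persists in the nonlinear equation. For the sine-Gordon equation we obtain the same formula for the growth rate and determine exactly when it vanishes (Theorem \ref{t:sg}).

The proof of positivity evaluates no integrals. If $\Im q$ vanished on a band in the upper half plane, the speed $dq/dp$ would be real there. By Schwarz reflection it would then take conjugate values on the two gradient lines of $\Im p$ that leave a point of the band on opposite sides. Both lines are trapped in the upper half plane and run to infinity, where $dq/dp$ has positive imaginary part. This is a contradiction.

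Section 2 introduces the solutions under study and constructs $\Im p$ and $\Im q$ as space-time averages. Section 3 computes the growth rate. Section 4 contains the reflection argument and its consequences, and Section 5 treats the sine-Gordon equation. Section 6 lists the questions that remain.

\section{Periodic and Finite-Gap Solutions of the NLS}

Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Equation \eqref{nls} is the compatibility condition of the Zakharov--Shabat pair \cite{ZS}
\begin{equation}\label{lax}
v_x=Uv,\qquad v_t=Vv,
\end{equation}
where
\[
U=-i\lambda\sigma_3+Q,\qquad
Q=\begin{pmatrix}0&\psi\\-\bar\psi&0\end{pmatrix},\qquad
V=2\lambda U+i\begin{pmatrix}|\psi|^2&\psi_x\\ \bar\psi_x&-|\psi|^2\end{pmatrix}.
\]
We write $\lambda=a+ib$ and $z=(x,t)$ throughout. The transfer matrix $T(z,z')$ of \eqref{lax} from $z'$ to $z$ is entire in $\lambda$, has determinant one, and is unitary for real $\lambda$. We also use the equations
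\begin{equation}\label{ad}
\Psi_x=[U,\Psi],\qquad \Psi_t=[V,\Psi].
\end{equation}
By a \emph{wave} we mean a smooth solution $\psi\not\equiv0$ of \eqref{nls} on $\R^2$ of one of two kinds.
\begin{itemize}
\item[(P)] $\psi$ is $L$-periodic in $x$. We then set $M=T(z+(L,0),z)$, $\Delta=\frac12\tr M$ and $\Psi=i(M-\Delta)$.
\item[(F)] $\psi$ is a finite-gap solution of genus $N-1\ge0$. That is, \eqref{ad} has a solution $\Psi=\lambda^N\sigma_3+\cdots$ which is a polynomial in $\lambda$ with traceless Hermitian coefficients, and $\det\Psi$ has simple zeros.
\end{itemize}
In both cases $\Psi$ solves \eqref{ad}, and $R(\lambda)=-\det\Psi$ is independent of $z$ and nonnegative on $\R$. In case (P), $R=1-\Delta^2$.

A wave is bounded on $\R^2$ together with each of its derivatives. In case (P) this is the usual consequence of the conservation laws. In case (F) we have $\|\Psi\|=\sqrt R$ for real $\lambda$, so the coefficients of $\Psi$ are bounded. The off-diagonal part of the coefficient of $\lambda^{N-1}$ is $iQ$, and so the first equation of \eqref{ad} is a polynomial ODE for these coefficients. We put $K=\sup|\psi|$. We let $m$ be the upper limit, as $\tau\to\infty$, of the average of $|\psi|^2$ over $[0,\tau]^2$; in case (P) this is $L^{-1}\int_0^L|\psi|^2dx$. The matrix $\Psi$ is bounded in $z$, locally uniformly in $\lambda$. Hence its two eigenlines are uniformly transverse wherever $R\ne0$.

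We need two facts about large $\lambda$. The first is the standard relation
\begin{equation}\label{disc}
\Delta(\lambda)-\cos L\lambda\to0\quad\text{as $\lambda\to\infty$ in a horizontal strip}
\end{equation}
in case (P). For the second, call a radius $\Lambda$ \emph{admissible} if it is large and, in case (P), belongs to $(\Z+\frac12)\pi/L$. On admissible circles $|\lambda|=\Lambda$ we have $R\ne0$ and
\begin{equation}\label{large}
\Psi/\sqrt R=\pm(\sigma_3+iQ/\lambda)+O(\Lambda^{-2})
\end{equation}
uniformly in $z$. This is immediate in case (F). In case (P) the slope $\mu=v_2/v_1$ solves $\mu_x=2i\lambda\mu-\bar\psi-\psi\mu^2$, and $\bar\psi/(2i\lambda)+\bar\psi_x/(2i\lambda)^2$ solves this equation up to $O(\Lambda^{-2})$. On admissible circles, $\partial_x-2i\lambda$ has a uniformly bounded inverse on continuous $L$-periodic functions. A contraction argument gives a periodic solution $\mu=\bar\psi/(2i\lambda)+O(\Lambda^{-2})$, and the slope $v_1/v_2$ is treated in the same way. The two eigenlines of $M$ so obtained have the distinct multipliers $e^{\mp iL\lambda}(1+O(\Lambda^{-1}))$, and \eqref{large} follows.

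For a nonzero solution $v$ of \eqref{lax} define a point $(\nu,n)$ of the unit sphere in $\C\times\R$ by
\[
\nu=\nu(v)=\frac{2v_1\bar v_2}{|v|^2},\qquad n=\frac{|v_1|^2-|v_2|^2}{|v|^2}.
\]
Direct calculation gives
\begin{equation}\label{ids}
\begin{gathered}
\partial_x\log|v|=bn,\qquad \partial_t\log|v|=4abn+2b\Im(\bar\psi\nu),\\
n_x=2b|\nu|^2+2\Re(\bar\psi\nu).
\end{gathered}
\end{equation}

Let $X$ be the Riemann surface of $y=\sqrt{R(\lambda)}$ over $\C$. Its branch points are the zeros of $R$ of odd order, and none of them is real. Let $P\mapsto P^*$ exchange the sheets. For $P=(\lambda,y)$ with $y\ne0$, let $v(z,P)$ be a nonzero solution of \eqref{lax} with $\Psi v=yv$. If a harmonic function $h$ on $X$ is odd under $P\mapsto P^*$, then $|h|$ is a continuous subharmonic function of $\lambda$. In particular,
\begin{equation}\label{liou}
\text{a bounded odd harmonic function that vanishes over $\R$ is zero.}
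\end{equation}
In the spirit of \cite{JM}, we now construct $\Im p$ and $\Im q$ as Lyapunov exponents. This avoids any discussion of periods in infinite genus.

\begin{lemma}\label{l:GH}
There are odd harmonic functions $G,H$ on $X$, vanishing over $\R$, such that
\begin{equation}\label{lyap}
\log\frac{|v(z+(x,t),P)|}{|v(z,P)|}=G(P)x+H(P)t+o(|x|+|t|)
\end{equation}
as $(x,t)\to\infty$, uniformly in $z$ and locally uniformly on $\{y\ne0\}$. They satisfy
\begin{equation}\label{bounds}
|b|-K\le|G|\le|b|,\qquad |H-4aG|\le m .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbf e$ be $(1,0)$ or $(0,1)$, and set
\[
\ell_{\tau,z}(P)=\frac1\tau\log\frac{|v(z+\tau\mathbf e,P)|}{|v(z,P)|}.
\]
By \eqref{ids} these functions are uniformly bounded over compact subsets of $\C$. Fix $P_0$ with $y\neq0$, and apply the projection $\frac12(1+\Psi/y)$ to a unit eigenvector at $(z,P_0)$. This gives an eigenvector $e(z,P)$ that is holomorphic in $P$ and has norm in $[\frac12,2]$ on a disc independent of $z$. Since $T(z+\tau\mathbf e,z)e(z,P)$ is a nonvanishing holomorphic multiple of $e(z+\tau\mathbf e,P)$, the function $\ell_{\tau,z}$ is within $O(1/\tau)$ of a harmonic function on that disc.

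Hence every sequence $\ell_{\tau_k,z_k}$ with $\tau_k\to\infty$ has a subsequence converging locally uniformly on $\{y\ne0\}$. The limit is harmonic and locally bounded, so it extends harmonically to $X$. It vanishes over $\R$. It is odd, because $\det T=1$ and transversality give $\ell_{\tau,z}(P)+\ell_{\tau,z}(P^*)=O(1/\tau)$. We must show that the limit is unique.

Take $\mathbf e=(1,0)$. Then $|\ell_{\tau,z}|\le|b|$. For $b>K$ every solution satisfies
\[
\partial_x(|v_1|^2-|v_2|^2)\ge2(b-K)|v|^2,
\]
and there is a symmetric inequality for $b<-K$. Therefore $\|T(z+\tau\mathbf e,z)\|\ge e^{(|b|-K)\tau}$, and $|\ell_{\tau,z}|\ge|b|-K-O(1/\tau)$. By continuity, if $|b|>K$ the sign of $\ell_{\tau,z}(P)$ is the same for all $z$ and all large $\tau$. Two limits thus differ by at most $2K$, and they coincide by \eqref{liou}. This defines $G$.

Now take $\mathbf e=(0,1)$, and let $H$ be a limit along $(\tau_k,z_k)$. Write $\langle\cdot\rangle$ for the average over the square $z_k+[0,\tau_k]^2$. By what we have just proved, the increments of $\log|v|$ along any two full vertical segments of the square differ by $o(\tau_k)$. Hence $\langle\partial_t\log|v|\rangle\to H$, while $\langle\partial_x\log|v|\rangle\to G$ and $\langle n_x\rangle\to0$. Put $Z=\langle b\bar\psi\nu\rangle$, $s=\langle|b\nu|^2\rangle$ and $m_k=\langle|\psi|^2\rangle$. Averaging \eqref{ids} and using the Cauchy--Schwarz inequality, we find
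\[
H-4aG=2\Im Z+o(1),\qquad \Re Z=-s+o(1),\qquad |Z|^2\le m_ks .
\]
Thus $(\Im Z)^2\le s(m_k-s)+o(1)\le m_k^2/4+o(1)$, and $|H-4aG|\le\limsup m_k\le K^2$. By \eqref{liou} the limit $H$ is unique. Taking $z_k=0$ gives the bound by $m$.
\end{proof}

The quasimomentum and quasienergy are the holomorphic differentials $dp=2i\,\partial G$ and $dq=2i\,\partial H$. We always choose local primitives with $\Im p=G$ and $\Im q=H$. In case (P) the multiplier of $v(\cdot,P)$ is $\rho=\Delta-iy$, and $G=L^{-1}\log|\rho|$. So $\rho=e^{-iLp}$ and $\Delta=\cos Lp$ for a suitable primitive. In case (F), \eqref{large}, \eqref{ids} and \eqref{bounds} give $G=\pm b+O(|\lambda|^{-1})$ and $H=\pm4ab+O(1)$. So $dp$ and $dq$ are the usual differentials of the second kind, with real periods and principal parts $\pm d\lambda$ and $\pm4\lambda\,d\lambda$.

The \emph{Lax spectrum} is $\Sigma=\{\lambda:G=0\}$. It contains $\R$ and the zeros of $R$. The zero set of $G$ on $X$ is a locally finite union of analytic arcs, which we call \emph{bands}. A band is \emph{non-real} if it does not lie over $\R$. On $\Omega=\C\setminus\Sigma$ we regard $G$ and $H$ as functions of $\lambda$ by choosing the sheet where $G>0$. Finally we set
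\[
\gamma_*=2\sup_\Sigma|H|\le2m .
\]

\begin{lemma}\label{l:basic}
The surface $X$ has a branch point. If $G(P)=0$ and $y\neq0$, then $|v(x,t,P)|/|v(0,t,P)|$ is bounded above and below on $\R^2$ by positive constants.
\end{lemma}

\begin{proof}
Consider case (P). The second claim holds because $|\rho|=1$ and $|\partial_x\log|v||\le|b|$. If there were no branch point, $G$ would be harmonic on $\C$ on each sheet, and \eqref{bounds} would force $G=\pm b$. Then $|n|\equiv1$ by \eqref{ids}, so one component of $v$ would vanish identically, and $\psi\equiv0$.

In case (F) the first claim is clear. For the second, fix $(x,t)$ and put
\[
f(P)=\log\frac{|v(x,t,P)|}{|v(0,t,P)|}-xG(P).
\]
Since the zeros of $R$ are simple, $\Psi-y$ has rank one everywhere. Its kernel defines a holomorphic map from the compactified surface $\bar X$ to $\C P^1$. This map depends continuously on the coefficients of $\Psi$, which range over a compact set on which $R$ is fixed. By \eqref{large}, $f\to0$ at the two points at infinity. Thus $f$ is smooth on $\bar X$, and its Laplacian is a fixed multiple of the difference of the pullbacks of the Fubini--Study form by two such maps. The Laplacian is therefore bounded independently of $(x,t)$. Since $f$ vanishes at infinity, so is $f$.
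\end{proof}

\section{Growth Rate Calculations}

We write $\|\cdot\|$ for the norm of $L^2(\R)$ and $\|\cdot\|_{-1}$ for that of $H^{-1}(\R)$. If $v$ solves \eqref{lax}, then the squared eigenfunctions
\begin{equation}\label{sq}
\varphi_c=cv_1^2-\bar c\,\bar v_2^{\,2},\qquad c\in\C,
\end{equation}
solve \eqref{lin}, as one checks by differentiation. Note that $|\varphi_1|^2+|\varphi_i|^2\ge|v|^4$.

We begin with a lower bound for $\|S(t)\|$. Take $v=v(\cdot,P)$ with $G=0$, $H\ge0$ and $y\ne0$, and let $\chi=\sech\delta x$. For $c\in\{1,i\}$, the function $\chi\varphi_c$ solves \eqref{lin} up to an error $O(\delta)\chi|v|^2$. For fixed $t$, Duhamel's formula gives
\[
\|S(t)(\chi\varphi_c(0))-\chi\varphi_c(t)\|\le C_t\,\delta\,\big\|\chi|v(0)|^2\big\| .
\]
By \eqref{lyap}, one of the two values of $c$ satisfies
\[
\|\chi\varphi_c(t)\|\ge e^{2Ht-o(t)}\big\|\chi|v(0)|^2\big\|,
\]
with $o(t)$ independent of $\delta$. Letting $\delta\to0$ we get $\|S(t)\|\ge e^{2Ht-o(t)}$. The points with $y\ne0$ are dense in $\Sigma$, so
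\begin{equation}\label{lower}
\liminf_{t\to\infty}t^{-1}\log\|S(t)\|\ge\gamma_* .
\end{equation}

For the upper bound, fix $\gamma>\gamma_*$ and a solution $\varphi$ of \eqref{lin} with Schwartz initial data. Put
\[
A=\sup_{0\le t\le\tau}e^{-\gamma t}\|\varphi(t)\|,\qquad
A_-=\sup_{0\le t\le\tau}e^{-\gamma t}\|\varphi(t)\|_{-1}.
\]
The constants below do not depend on $\tau$ or $\varphi$.

We first dispose of high frequencies by a modified energy. Let $J=(1-\partial_x^2)^{-1}$ and $B=\Re\int\bar\psi^2\varphi\,J\varphi\,dx$. Using \eqref{lin}, the identity $J\partial_x^2=J-1$ and integration by parts, we obtain
\[
\frac d{dt}\|\varphi\|^2=4\Im\int\bar\psi^2\varphi^2dx,\qquad
\frac{dB}{dt}=2\Im\int\bar\psi^2\varphi^2dx+O(\|\varphi\|\,\|\varphi\|_{-1}).
\]
Also $|B|\le C\|\varphi\|\,\|\varphi\|_{-1}$. Integrating the derivative of $\|\varphi\|^2-2B$ gives $A^2\le C\|\varphi(0)\|^2+CAA_-$, and hence
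\begin{equation}\label{high}
A\le C\|\varphi(0)\|+CA_- .
\end{equation}

To estimate $A_-$ we use a contour integral, as in the classical completeness proofs for decaying potentials \cite{K}. Our contour is compact, so we need no information about the distant bands. Let $\delta U$ and $\delta V$ be the variations of $U$ and $V$ in the direction $\varphi$, and let $D_x=\partial_x-[U,\cdot\,]$ and $D_t=\partial_t-[V,\cdot\,]$. Then \eqref{lin} reads $D_t\delta U=D_x\delta V$.

For $\lambda\in\Omega$ let $P$ be the point over $\lambda$ with $G>0$, and put
\[
W=\Psi/y,\qquad v_+=v(\cdot,P),\qquad v_-=v(\cdot,P^*),\qquad e_\pm=v_\pm v_\pm^{\mathsf T}\sigma_2 .
\]
The matrices $W,e_+,e_-$ form a basis of the traceless matrices and are annihilated by $D_x$ and $D_t$. The projection onto the span of $e_\pm$ along $W$ is $\mathcal PY=Y-\frac12W\tr(WY)$. Write $\mathcal P\delta U=g_+e_++g_-e_-$ and $\mathcal P\delta V=h_+e_++h_-e_-$, so that $\partial_tg_\pm=\partial_xh_\pm$. Define
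\[
\Theta=-e_+\int_x^\infty g_+\,dx'+e_-\int_{-\infty}^xg_-\,dx' .
\]
By \eqref{lyap} the kernels here decay exponentially. So $\Theta$ is holomorphic on $\Omega$ with values in $L^2$, and $\|\Theta\|\le C\|\varphi\|$ locally uniformly on $\Omega$. Moreover $D_x\Theta=\mathcal P\delta U$ and $D_t\Theta=\mathcal P\delta V$. Let $\mathcal T(t,s)$ denote conjugation by $T((x,t),(x,s))$. The second equation gives
\begin{equation}\label{duh}
\Theta(t)=\mathcal T(t,0)\Theta(0)+Y_0-Y_1,
\end{equation}
where
\[
Y_0=\int_0^t\mathcal T(t,s)\,\delta V(s)\,ds,\qquad
Y_1=\tfrac12W(t)\int_0^t\tr(W\delta V)(s)\,ds .
\]

Take an admissible $\Lambda$. Choose $\eps\in[\Lambda^{-2},2\Lambda^{-2}]$ so that $\Gamma=\{|\lambda|\le\Lambda,\ G=\eps\}$ is smooth and transverse to the circle $|\lambda|=\Lambda$. Let $\mathcal C'$ be the part of the positively oriented circle where $G>\eps$, and let $\mathcal C''$ be the rest. On the circle, \eqref{large} and \eqref{ids} give $\pm\partial_x\log|v_\pm|\ge|b|/2$. Therefore $|b|\ge\eps$ on $\mathcal C'$, $|b|\le2\eps$ on $\mathcal C''$, and $\|\Theta\|\le C\|\varphi\|/|b|$. Here and below $C$ is independent of $\Lambda$. The $(1,2)$ entry of $D_x\Theta=\mathcal P\delta U$ is
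\[
\partial_x\Theta_{12}+2i\lambda\Theta_{12}+2\psi\Theta_{11}=\varphi+O(\Lambda^{-2})|\varphi| .
\]
Hence $\|\Theta_{12}-\varphi/(2i\lambda)\|_{-1}\le C\|\varphi\|/(\Lambda|b|)$, and integration yields
\begin{equation}\label{recon}
\Big\|\pi\varphi(t)-\int_{\mathcal C'}\Theta_{12}(t)\,d\lambda\Big\|_{-1}\le C\,\frac{\log\Lambda}{\Lambda}\,\|\varphi(t)\| .
\end{equation}
We estimate in turn the contributions of the three terms of \eqref{duh} to this integral.

For $Y_1$ we compute
\[
\tr(W\delta V)=2\lambda(W_{21}\varphi-W_{12}\bar\varphi)+4iW_{11}\Re(\bar\psi\varphi)+i(W_{21}\varphi_x+W_{12}\bar\varphi_x).
\]
By \eqref{large}, the first two terms cancel up to $O(\Lambda^{-1})|\varphi|$, and $W_{12}$, $W_{21}$ and $W_x=[U,W]$ are $O(\Lambda^{-1})$. So $\|(Y_1)_{12}\|_{-1}\le C\Lambda^{-2}e^{\gamma t}A$, and $Y_1$ contributes at most $C\Lambda^{-1}e^{\gamma t}A$.

The term $Y_0$ is entire, so its integral over $\mathcal C'$ is minus its integral over $\mathcal C''$. On $\mathcal C''$ the Hermitian part of $V$ is $O(\Lambda^{-1})$. Thus $\mathcal T(t,s)$ is bounded by $Ce^{C(t-s)/\Lambda}$. Since
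\[
\partial_xT((x,t),(x,s))=U(x,t)T-TU(x,s),
\]
its $x$-derivative is bounded by $C\Lambda e^{C(t-s)/\Lambda}$. For large $\Lambda$ we get $\|Y_0\|_{-1}\le C\Lambda e^{\gamma t}A$. The length of $\mathcal C''$ is $O(\Lambda^{-2})$, so $Y_0$ also contributes at most $C\Lambda^{-1}e^{\gamma t}A$.

The first term of \eqref{duh} is holomorphic on $\Omega$, so its integral can be moved from $\mathcal C'$ to $\Gamma$. We claim that $2|H|<\gamma$ on $\Gamma$ when $\Lambda$ is large. Consider points $\lambda_k=a_k+ib_k\in\Gamma$ for radii $\Lambda_k\to\infty$, so that $(1+|\lambda_k|)G(\lambda_k)\to0$. Any finite limit point lies in $\Sigma$, where $2|H|\le\gamma_*$. If instead $\lambda_k\to\infty$, then $b_k\to0$; this follows from \eqref{disc} and \eqref{bounds} in case (P), and from $G=|b|+o(1)$ in case (F). The subharmonic function $|H-4a_kG|$ vanishes on $\R$ and is at most $m+4$ on the unit disc about $a_k$. It is therefore $O(|b_k|)$ at $\lambda_k$, and $H(\lambda_k)\to0$. This proves the claim. By \eqref{lyap}, the first term contributes at most $C_\Lambda e^{\gamma t}\|\varphi(0)\|$.

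Altogether,
\[
A_-\le C\,\frac{\log\Lambda}{\Lambda}\,A+C_\Lambda\|\varphi(0)\| .
\]
We insert this in \eqref{high} and fix $\Lambda$ large, to get $A\le C_\gamma\|\varphi(0)\|$. Together with \eqref{lower} this proves our first theorem.

\begin{thm}\label{t:rate}
For every wave,
\[
\lim_{t\to\infty}\frac1t\log\|S(t)\|_{L^2\to L^2}=\gamma_*=2\sup_\Sigma|H|\le2m .
\]
\end{thm}

For the plane wave $\sqrt m\,e^{2imt}$ we have $p=\sqrt{\lambda^2+m}$ and $q=2\lambda p$. On the imaginary band $|H|=2|b|\sqrt{m-b^2}$, so $\gamma_*=2m$ and the bound is sharp.

\section{Instability of the Non-Real Bands}

We now show that $\gamma_*>0$. The speed $w=dq/dp$ is even under $P\mapsto P^*$, so it is a meromorphic function of $\lambda$. We first check that
\begin{equation}\label{speed}
w=4\lambda+O(1)\quad\text{as $|b|\to\infty$, uniformly in $a$.}
\end{equation}
Let $\lambda_0=a_0+ib_0$ with $b_0>0$ large. On the disc $|\lambda-\lambda_0|\le b_0/2$, \eqref{bounds} gives $G-b=O(1)$ and
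\[
H-4a_0G-\Im\big(2(\lambda-a_0)^2\big)=(H-4aG)+4(a-a_0)(G-b)=O(b_0).
\]
The gradient estimate for harmonic functions gives $p'=1+O(1/b_0)$ and $q'-4a_0p'=4ib_0+O(1)$ at $\lambda_0$. This proves \eqref{speed} in the upper half plane, and the lower one is similar.

Suppose that $H$ vanishes identically on a non-real band. After shrinking the band we may assume that $dp\ne0$ on it and that it lies over an open half plane, say the upper one. For $P_0$ on the band, let $P(s)$ be the maximal solution in $X\setminus\{dp=0\}$ of
\begin{equation}\label{traj}
dp(\dot P)=i,\qquad P(0)=P_0 .
\end{equation}
Then $G(P(s))=s$. Since $G$ vanishes over $\R$, the whole trajectory lies over the upper half plane.

\begin{lemma}\label{l:complete}
For all but countably many $P_0$, the trajectory $P(s)$ is defined for all $s\in\R$.
\end{lemma}

\begin{proof}
Let $s_*$ be a finite endpoint of the interval of existence. Suppose first that $P(s)$ has a limit point $P_*\in X$ as $s\to s_*$. Near $P_*$ a primitive $p$ is a finite branched covering of a disc, and $p(P(s))$ moves vertically at unit speed. Hence $P(s)\to P_*$, and $dp(P_*)=0$ by maximality. There are countably many zeros of $dp$, finitely many trajectories end at each of them, and each trajectory meets $\{G=0\}$ at most once. So this happens for only countably many $P_0$.

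Otherwise $\lambda\to\infty$ as $s\to s_*$, and by \eqref{bounds} it does so in a horizontal strip. In case (F) this is impossible, since $dp/d\lambda\to\pm1$ and so $\dot\lambda$ is bounded. In case (P), $\Delta=\cos L(p(P_0)+is)$ has a limit as $s\to s_*$. This contradicts \eqref{disc}, because $\cos L\lambda=(-1)^k\cosh Lb$ whenever $a=k\pi/L$.
\end{proof}

Fix a trajectory defined on all of $\R$. Near $P_0$ we can write $q=f(p)$ with $f$ holomorphic. Both $p$ and $q$ are real on the band, so $f$ is real on a real interval. Since $w(P(s))=f'(p(P_0)+is)$, it follows that
\begin{equation}\label{reflect}
w(P(-s))=\overline{w(P(s))}
\end{equation}
for small $s$. Both sides are real analytic on $\R$, so \eqref{reflect} holds for all $s$. On the other hand, $b\ge|G|=|s|$ along the trajectory. By \eqref{speed}, $\Im w(P(s))\to+\infty$ both as $s\to+\infty$ and as $s\to-\infty$. This contradicts \eqref{reflect}.

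Thus $H$ has only isolated zeros on each non-real band. Such bands exist, since by Lemma \ref{l:basic} there is a branch point, and $G$ vanishes there. Normalize $p$ and $q$ to vanish at a branch point. On a band through it, $\kappa=2p$ is real and is the wave number of the modulation \eqref{sq}. In case (P) this means that $v_1^2$ and $v_2^2$ have the multiplier $\rho^2=e^{-i\kappa L}$. As $\kappa$ is not constant on the band, its values include one of $\pm2\pi/(kL)$ for each large integer $k$, at points tending to the branch point. We have arrived at our main result.

\begin{thm}\label{t:bands}
For every wave, $H$ has only isolated zeros on each non-real band, and $\gamma_*>0$. On each band through a branch point, the modes \eqref{sq} at all sufficiently close points with $\kappa\ne0$ are bounded in $x$ and have the nonzero exponential rate $2H$ in $t$. Exchanging the sheets reverses the sign of this rate. In particular, an $L$-periodic wave has exponentially growing perturbations of period $kL$ for every sufficiently large integer $k$.
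\end{thm}

Theorems \ref{t:rate} and \ref{t:bands} together give \eqref{main}.

Let us compare this with modulation theory. In case (F) the Whitham system takes the Riemann invariant form $E_t=w(E)E_x$, with one equation for each branch point $E$ \cite{FL}. If $dp\ne0$ at the point of $X$ over $E$, then $q$ is an odd function of $p$ there, and
\[
2H=\kappa\,\Im w(E)+O(\kappa^3).
\]
So the Whitham speed gives the first Taylor coefficient of the growth rate. Theorem \ref{t:bands} says that some coefficient is always nonzero. For most curves it is the first one.

\begin{cor}\label{c:whitham}
Fix $N\ge1$, and consider the curves with distinct branch points $E_1,\dots,E_N$ in the upper half plane. Outside a proper real analytic subset of these configurations, all $2N$ Whitham speeds are finite and non-real, and the growth rate at every branch point is of order $|\kappa|$.
\end{cor}

\begin{proof}
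Write $dp=\mathsf p(\lambda)\,d\lambda/y$ and $dq=\mathsf q(\lambda)\,d\lambda/y$. The real polynomials $\mathsf p$ and $\mathsf q$ depend real analytically on the $E_j$, because the reality of the periods is a nonsingular linear system for their coefficients. The functions $F_j=\Im\big(\mathsf q(E_j)\overline{\mathsf p(E_j)}\big)$ are permuted by relabeling, and the configuration space is connected. It therefore suffices to find one curve for which one $F_j$ is nonzero.

For $N=1$ take the plane wave. For $N\ge2$ take $R=\lambda^{2N}+1$, and put
\[
I_k=\int_0^1\frac{r^k\,dr}{\sqrt{1-r^{2N}}},\qquad c=\frac{I_N}{I_{N-2}},\qquad c'=\frac{I_{N+1}}{I_{N-3}},
\]
with $c'=0$ if $N=2$. Then $0\le c'<c<1$. We claim that
\[
\mathsf p=\lambda^N-c\lambda^{N-2},\qquad \mathsf q=4(\lambda^{N+1}-c'\lambda^{N-3}).
\]
The principal parts are correct. At a branch point $E^N=\pm i$, so the radial integrals from $0$ to $E$ are the real numbers $\pm iI_N(E-\bar E)$ and, for $N\ge3$, $\pm4iI_{N+1}(E^2-\bar E^2)$. For $N=2$ the differential $dq=2\,dy$ is exact. Thus all periods are real, which proves the claim. At $E_j=e^{i\theta}$ we find
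\[
F_j=4\big[(1-cc')\sin\theta-(c-c')\sin3\theta\big].
\]
For $N\ge3$ some branch point has $\theta\in[\pi/3,2\pi/3]$, and there $F_j>0$. For $N=2$ and $\theta=\pi/4$ we get $F_j=4(1-c)\sin\theta>0$.
\end{proof}

The growing modes can be followed into the nonlinear regime by a Darboux transformation, as in the construction of homoclinic orbits in \cite{EFM2,LM}. We apply the transformation twice, so that the new solution starts near $\psi$ itself.

\begin{cor}\label{c:nonlinear}
For every wave $\psi$ there are $\delta_0,C>0$ with the following property. For each small $\delta>0$ there is a smooth bounded solution $\tilde\psi$ of \eqref{nls} with $\|\tilde\psi(0)-\psi(0)\|_{L^\infty}\le\delta$ and
\[
\|\tilde\psi(t)-\psi(t)\|_{L^\infty}\ge\delta_0\quad\text{at some time }0<t\le C\log(1/\delta).
\]
If $\psi$ is $L$-periodic and $k$ is any sufficiently large integer, then $\tilde\psi$ can be chosen $kL$-periodic, with $\tilde\psi(t)$ at distance at least $\delta_0$ from every $L$-periodic function. In this case $\delta_0$ and $C$ depend on $k$.
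\end{cor}

\begin{proof}
We recall the transformation \cite{MS}. Let $v\ne0$ solve \eqref{lax} at a non-real point $\lambda$, and let $\Pi$ be the orthogonal projection onto $v$. Then $\psi+2b\nu(v)$ solves \eqref{nls}, and
\[
D(\mu)=(\mu-\lambda)\Pi+(\mu-\bar\lambda)(1-\Pi)
\]
maps solutions of the old Lax pair at $\mu$ to solutions of the new one.

By Theorem \ref{t:bands} we can choose $P$ with $G=0$, $H>0$ and $y\ne0$. Let $v_+=v(\cdot,P)$, $v_-=v(\cdot,P^*)$ and $\psi^\flat=\psi+2b\nu(v_+)$. Because $v_+$ is an eigenvector of $\Psi(\lambda)$ and $\Psi(\bar\lambda)=\Psi(\lambda)^*$, the matrix $\Psi^\flat=D\Psi D^{-1}$ has no poles. It follows that $\psi^\flat$ is a wave of the same kind, with the same $R$. It also has the same $G$ and $H$, since $D(\mu)^{\pm1}$ is bounded for $\mu\ne\lambda,\bar\lambda$.

The solution $f_-=D(\lambda)v_-$ for $\psi^\flat$ belongs to $P^*$ and is orthogonal to $v_+$. Hence $\nu(f_-)=-\nu(v_+)$. Let $f_+$ be the solution for $\psi^\flat$ that belongs to $P$, and define
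\[
\psi_\zeta=\psi^\flat+2b\,\nu(f_-+\zeta f_+),\qquad\zeta\in\C .
\]
These are solutions of \eqref{nls}, and $\psi_0=\psi$. By Lemmas \ref{l:GH} and \ref{l:basic}, the ratio $|f_+|/|f_-|$ is uniformly comparable to its value $r(t)=e^{2Ht+o(|t|)}$ at $x=0$. Thus $\|\psi_\zeta(0)-\psi(0)\|_{L^\infty}\le C|\zeta|$, and $|\zeta|r(t)=1$ at a time $t=O(\log(1/|\zeta|))$.

At that time and at $x=0$, let $\arg\zeta$ vary. The point $(\nu,n)$ associated with $f_-+\zeta f_+$ runs through a circle on the sphere. Its radius is bounded below, because $f_+$ and $f_-$ are uniformly transverse. The projection of the circle to the $\nu$-plane has the same diameter. Some value of $\arg\zeta$ therefore gives the first assertion.

In case (P), choose $P$ so that in addition $\rho^{2k}=1$ and $\rho^2\ne1$. Then $\psi_\zeta(x+L,t)=\psi_{\rho^2\zeta}(x,t)$, so $\psi_\zeta$ is $kL$-periodic. Let $(\nu,n)$ and $(\nu',n')$ be the points associated with $\zeta$ and $\rho^2\zeta$. At the time chosen above, their distance is at least some $d>0$ for all $x$, with $d$ independent of $\zeta$. The function $|f_-+\zeta f_+|$ is $kL$-periodic, so by \eqref{ids} there is an $x$ at which $n=0$. There $|\nu|=1$ and
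\[
|\nu-\nu'|\ge1-\Re(\bar\nu\nu')\ge d^2/2 .
\]
Hence $|\psi_\zeta(x+L,t)-\psi_\zeta(x,t)|\ge|b|d^2$, which gives the second assertion.
\end{proof}

In particular, for periodic waves the instability cannot be removed by translations and phase rotations, or by any motion along the $L$-periodic isospectral set.

\section{The Sine-Gordon Equation}

We turn to
\begin{equation}\label{sg}
u_{tt}-u_{xx}+\sin u=0 .
\end{equation}
Now $S(t)$ denotes the solution operator on $H^1(\R)\times L^2(\R)$ of
\begin{equation}\label{sglin}
\varphi_{tt}-\varphi_{xx}+(\cos u)\varphi=0 .
\end{equation}
In the variables $\xi=(x+t)/2$ and $\eta=(x-t)/2$, a Lax pair for \eqref{sg} is \cite{AKNS}
\begin{equation}\label{sglax}
v_\xi=-i\big(\lambda\sigma_3+\tfrac12u_\xi\sigma_2\big)v,\qquad
v_\eta=\frac{i}{4\lambda}(\sigma_3\cos u+\sigma_1\sin u)\,v,\qquad\lambda\ne0 .
\end{equation}
The first equation is a Zakharov--Shabat system. The unitary substitution $v=e^{-iu\sigma_2/2}v'$ produces the same pair with
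\begin{equation}\label{sym}
(\xi,\eta,u,\lambda)\quad\text{replaced by}\quad(\eta,\xi,-u,\lambda'),\qquad\lambda'=-1/(4\lambda).
\end{equation}
We write $b'=\Im\lambda'=b/(4|\lambda|^2)$.

We consider smooth real solutions of two kinds. In case (P), $u$ is $L$-periodic in $x$ modulo $2\pi$, and $\Psi=i(M-\Delta)$ as before. Then \eqref{disc} holds with $\cos(L\lambda/2)$ in place of $\cos L\lambda$. In case (F), the analogue of \eqref{ad} has a nonzero polynomial solution $\Psi$ with traceless Hermitian coefficients whose determinant has only simple zeros. This includes the real finite-gap solutions \cite{BBEIM}, whose branch points are usually recorded in the variable $\lambda^2$.

In both cases $u_\xi$ and $u_\eta$ are bounded, say by $2K$. By \eqref{sym} it is enough to check this for $u_\xi$. In case (F) it is read off from the two leading coefficients of $\Psi$, as in Section 2. In case (P) it follows from conservation of energy, the conservation law
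\[
\big(u_{\xi\xi}^2-\tfrac14u_\xi^4\big)_\eta=\big(u_\xi^2\cos u\big)_\xi ,
\]
the identity $u_{\xi\xi}=2\partial_xu_\xi-\sin u$, and the Gagliardo--Nirenberg inequality.

Let $X$ be the Riemann surface of $\sqrt{-\det\Psi}$ over $\C\setminus\{0\}$. Statement \eqref{liou} remains true. The construction of $G$ in Lemma \ref{l:GH} applies in the direction $\xi$, and by \eqref{sym} in the direction $\eta$. It gives odd harmonic exponents $\alpha$ and $\beta$ with
\begin{equation}\label{ab}
|b|-K\le|\alpha|\le|b|,\qquad |b'|-K\le|\beta|\le|b'| .
\end{equation}
Thus \eqref{lyap} holds with $G=(\alpha+\beta)/2$ and $H=(\alpha-\beta)/2$. We define $dp$, $dq$, $\Sigma$, $\Omega$ and $\gamma_*$ as before. The norm of the transfer matrix is unchanged by $\lambda\mapsto\pm\bar\lambda$. Hence so is the pair $\pm(G,H)$, and on $\Omega$ both $G$ and $H$ are even in $a$ and in $b$.

\begin{lemma}\label{l:sgrate}
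We have $\lim_{t\to\infty}t^{-1}\log\|S(t)\|=\gamma_*$.
\end{lemma}

\begin{proof}
Let $Z=\sum Z_j\sigma_j$ solve the analogue of \eqref{ad}. Then $\partial_\xi Z_2=2\lambda Z_1$ and $\partial_\eta Z_1=Z_2\cos u/(2\lambda)$, so $\varphi=Z_2$ solves \eqref{sglin}. For $Z=vv^{\mathsf T}\sigma_2$ we have $\sum Z_j^2=0$, and therefore $|\varphi|+|\varphi_x|+|\varphi_t|$ is comparable to $|v|^2$. The cutoff argument of Section 3 now gives \eqref{lower}.

For the upper bound, put $T=T(z,z')$ and
\[
\Phi(\lambda)=\tfrac12\tr(\sigma_2T\sigma_2T^{-1}),\qquad
\mathcal R(z,z')=\frac1{2\pi i}\oint_{|\lambda|=r}\Phi(\lambda)\,\frac{d\lambda}{\lambda},
\]
where the circle avoids the zeros of $\det\Psi$. As a function of $z$, $\mathcal R$ solves \eqref{sglin}. On the characteristic $\eta=\eta'$ the function $\Phi$ is entire and $\Phi(0)=1$. On $\xi=\xi'$ it is entire in $1/\lambda$ and $\Phi(\infty)=1$. So $\mathcal R=1$ on both characteristics. That is, $\mathcal R$ is the Riemann function, and the restriction of $\frac12\mathcal R$ to the forward light cone of $z'$ is the fundamental solution of \eqref{sglin}.

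Let $z-z'=(x,t)$ with $|x|\le t$. For $\lambda\in\Omega$, expand the inner matrix $\sigma_2$ in the basis $W,e_+,e_-$ at $z'$. This splits $\Phi$ into holomorphic terms $\Phi_0+\Phi_++\Phi_-$. Locally uniformly on $\Omega$,
\[
|\Phi_0|\le C,\qquad |\Phi_\pm|\le Ce^{\pm2(Gx+Ht)+o(t)} .
\]
Given $\gamma>\gamma_*$, take $\Lambda$ with $\Lambda^{-1}<r<\Lambda$ and $2/\Lambda<\gamma$. Then take a generic $\eps>0$ so small that $2|G|+2|H|<\gamma$ on $\{\Lambda^{-1}\le|\lambda|\le\Lambda,\ |G|\le\eps\}$. The part of the circle $|\lambda|=r$ where $|G|\le\eps$ contributes $O(e^{\gamma t})$ to $\mathcal R$, by \eqref{lyap}.

On the rest of the circle, we move the integral of $\Phi_-$ outward and that of $\Phi_+$ inward, through $\{G>\eps\}$. The new contours consist of arcs of $\{G=\eps\}$, where the integrands are $O(e^{\gamma t})$, and of circular arcs. On the latter, \eqref{ab} gives
\begin{align*}
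Gx+Ht&=G\,(x+t)-\beta t\ge-t/\Lambda&&\text{for }|\lambda|=\Lambda,\\
Gx+Ht&=G\,(x-t)+\alpha t\le t/\Lambda&&\text{for }|\lambda|=\Lambda^{-1}.
\end{align*}
Hence $|\mathcal R|\le Ce^{\gamma t}$ in the cone, uniformly in $z'$.

Finally, multiply a solution $\varphi$ of \eqref{sglin} by a function of $t$ that vanishes near $0$ and equals $1$ for $t\ge1$. The product solves \eqref{sglin} with zero data and a source that is bounded in $L^2$ and supported in $0\le t\le1$. By Young's inequality, $\|\varphi(t)\|\le Cte^{\gamma t}$ times the norm of the data for $t\ge1$. The energy inequality gives the same bound for $\varphi_x$ and $\varphi_t$.
\end{proof}

\begin{lemma}\label{l:sgbands}
The function $H$ does not vanish identically on any band that leaves $\R\cup i\R$.
\end{lemma}

\begin{proof}
Suppose it does. By symmetry we may take the band over the open first quadrant. Lemma \ref{l:complete} holds with the same proof: now $dp/d\lambda\to\pm\frac12$ at infinity in case (F), and escape to $\lambda=0$ is reduced to escape to infinity by \eqref{sym}. Choose a trajectory \eqref{traj} defined on all of $\R$. It cannot meet the real axis. Nor can it meet the imaginary axis, because $G$ is even in $a$ and so $i\R\cap\Omega$ is invariant under the flow. It therefore stays over the first quadrant.

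By \eqref{ab}, at each end of the trajectory either $b\to\infty$ or $b'\to\infty$. For large $b$ we have $G=b/2+O(1)$ and $H-G=O(1)$, so $dp/d\lambda\to\frac12$ and $w\to1$. By \eqref{sym}, $w\to-1$ as $b'\to\infty$. In view of \eqref{reflect}, the two ends are of the same type. Using the symmetries once more, we may assume that $b\to\infty$ at both.

On a half plane $b>B$ with $B$ large, let $\hat p$ be the primitive of $dp$ with $\Im\hat p=G>0$ and $\Re\hat p=0$ on $i\R$. It is univalent, its image contains an upper half plane, and $\Re\hat p>0$ for $a>0$. On that upper half plane write $\beta=G-H=h(\hat p)$. Then $h$ is harmonic and even in $\Re\hat p$. By \eqref{ab} it tends to zero at infinity.

Continue the primitive $p$ with $p(P_0)=0$ along a thin neighborhood of the trajectory. By Schwarz reflection, $G$ and $H$ are odd there under $p\mapsto\bar p$. Near the end $s\to+\infty$ we have $\hat p=c_1+p$. Near the other end we must exchange sheets, which reverses the signs of $G$ and $H$, and we have $\hat p=c_2-p$. The constants $c_1$ and $c_2$ are positive, since both ends lie in the first quadrant. Therefore
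\[
h(c_1+p)=h(c_2-\bar p)=h(p-c_2)
\]
on an open set. So $h$ has the period $c_1+c_2>0$, and since it tends to zero it vanishes identically. Then $\beta\equiv0$ on a component of $X$, contrary to \eqref{ab}.
\end{proof}

Conversely, suppose that $\Sigma\subset\R\cup i\R$. On $\R$ we have $H=0$. At a point of an imaginary band where $y\ne0$ and $dp\neq0$, the sheets chosen on the two sides are opposite. So the two boundary values of $H|_\Omega$ are opposite. They are also equal, since $H$ is even in $a$. By continuity $H=0$ on all of $\Sigma$, and $\gamma_*=0$.

It remains to express this condition through the spectral curve. The branch points lie in $\Sigma\setminus\R$, so they must all be imaginary. Assume that they are. Then $X$ splits into two sheets over the open first quadrant. Take the sheet on which $\alpha>0$ for $b>K$. The function $\max(-\alpha,0)$ is bounded there. Extend it evenly to the second quadrant, and by zero to the lower half plane. The extension is continuous on $\C\setminus\{0\}$. Wherever it is positive it agrees locally with $|\alpha|$, and so is harmonic. It is thus a bounded subharmonic function, and must be zero. By the minimum principle $\alpha$ has no zeros over the quadrant, and by \eqref{sym} neither has $\beta$.

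Consequently $\alpha\beta=G^2-H^2$ has a fixed sign off the axes. We call a solution with no branch points off the imaginary axis a \emph{kink train}. It is \emph{subluminal} if $|H|<|G|$ off the axes, and \emph{superluminal} if $|H|>|G|$ there. In the subluminal case $G\ne0$ off the axes. In the superluminal case $G$ has the sign of $\alpha$ for large $b$ and the opposite sign for large $b'$, so it vanishes somewhere in the quadrant. We have obtained the following classification.

\begin{thm}\label{t:sg}
Let $u$ be a smooth real solution of \eqref{sg} that is spatially periodic modulo $2\pi$ or finite-gap. Then $t^{-1}\log\|S(t)\|\to\gamma_*$, and the following are equivalent.
\begin{itemize}
\item[(a)] The linearized flow has no exponential growth, that is, $\gamma_*=0$.
\item[(b)] The Lax spectrum is contained in $\R\cup i\R$.
\item[(c)] $u$ is a subluminal kink train.
\end{itemize}
In particular, a single branch point off the imaginary axis forces exponential instability.
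\end{thm}

The vacuum $u=0$ counts here as a subluminal kink train without branch points, and $u=\pi$ as a superluminal one. The substitution $u(x,t)\mapsto u(t,x)+\pi$ preserves the class (F) and the spectral curve, and changes the sign of $\beta$. So of a finite-gap kink train and its image, exactly one is free of exponential instability. In genus one these are the subluminal and superluminal rotational waves, in agreement with \cite{JMMP,DMS}. By \eqref{ab}, $\Sigma\cap i\R$ is compact in $\C\setminus\{0\}$. Hence every periodic solution with infinitely many branch points is unstable.

\section{Discussion and open problems}

We have shown that the modulational instability of the focusing NLS equation is shared by all of its nonzero smooth periodic and finite-gap solutions. Adding phases can weaken the instability, but cannot remove it. There is no positive lower bound for $\gamma_*/m$: for the dnoidal wave of unit amplitude and modulus $k$ one has $\gamma_*=2\sqrt{1-k^2}$ (compare \cite{P}), while $m$ decays only logarithmically as $k\to1$.

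Three questions remain open here.

1. Corollary \ref{c:whitham} is a generic statement. We do not know whether there is a curve of higher genus on which all the Whitham speeds are real. On such a curve modulation theory would predict no instability, while Theorem \ref{t:bands} would still give one, at higher order in $\kappa$.

2. The perturbations in Corollary \ref{c:nonlinear} are periodic or merely bounded. Theorems \ref{t:rate} and \ref{t:bands} give linear instability for localized perturbations, but we have not proved the nonlinear counterpart. Likewise, Theorem \ref{t:sg} excludes exponential growth near subluminal kink trains but does not establish their nonlinear stability.

3. For Lax pairs of higher rank, such as that of the Manakov system, the modes are indexed by pairs of points of the spectral curve over the same $\lambda$. It would be interesting to know whether the reflection argument, applied to the curve of such pairs, classifies the stable waves there as well.

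\begin{thebibliography}{BBEIM}

\bibitem[AKNS]{AKNS} M. J. Ablowitz, D. J. Kaup, A. C. Newell and H. Segur, \emph{The inverse scattering transform: Fourier analysis for nonlinear problems}, Stud. Appl. Math. 53 (1974), 249--315.

\bibitem[BBEIM]{BBEIM} E. D. Belokolos, A. I. Bobenko, V. Z. Enol'skii, A. R. Its and V. B. Matveev, \emph{Algebro-Geometric Approach to Nonlinear Integrable Equations}, Springer, 1994.

\bibitem[BF]{BF} T. B. Benjamin and J. E. Feir, \emph{The disintegration of wave trains on deep water}, J. Fluid Mech. 27 (1967), 417--430.

\bibitem[CPW]{CPW} J. Chen, D. E. Pelinovsky and R. E. White, \emph{Periodic standing waves in the focusing nonlinear Schr\"odinger equation: rogue waves and modulation instability}, Physica D 405 (2020), 132378.

\bibitem[DMS]{DMS} B. Deconinck, P. McGill and B. L. Segal, \emph{The stability spectrum for elliptic solutions to the sine-Gordon equation}, Physica D 360 (2017), 17--35.

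\bibitem[DS]{DS} B. Deconinck and B. L. Segal, \emph{The stability spectrum for elliptic solutions to the focusing NLS equation}, Physica D 346 (2017), 1--19.

\bibitem[DU]{DU} B. Deconinck and J. Upsal, \emph{The orbital stability of elliptic solutions of the focusing nonlinear Schr\"odinger equation}, SIAM J. Math. Anal. 52 (2020), 1--41.

\bibitem[EFM1]{EFM1} N. Ercolani, M. G. Forest and D. W. McLaughlin, \emph{Modulational stability of two-phase sine-Gordon wavetrains}, Stud. Appl. Math. 71 (1984), 91--101.

\bibitem[EFM2]{EFM2} N. Ercolani, M. G. Forest and D. W. McLaughlin, \emph{Geometry of the modulational instability III: homoclinic orbits for the periodic sine-Gordon equation}, Physica D 43 (1990), 349--384.

\bibitem[FFM]{FFM} H. Flaschka, M. G. Forest and D. W. McLaughlin, \emph{Multiphase averaging and the inverse spectral solution of the Korteweg--de Vries equation}, Comm. Pure Appl. Math. 33 (1980), 739--784.

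\bibitem[FL]{FL} M. G. Forest and J.-E. Lee, \emph{Geometry and modulation theory for the periodic nonlinear Schr\"odinger equation}, in Oscillation Theory, Computation, and Methods of Compensated Compactness, IMA Vol. Math. Appl. 2, Springer, 1986, 35--69.

\bibitem[GH]{GH} T. Gallay and M. H\u{a}r\u{a}gu\c{s}, \emph{Stability of small periodic waves for the nonlinear Schr\"odinger equation}, J. Differential Equations 234 (2007), 544--581.

\bibitem[GLT]{GLT} S. Gustafson, S. Le Coz and T.-P. Tsai, \emph{Stability of periodic waves of 1D cubic nonlinear Schr\"odinger equations}, Appl. Math. Res. Express (2017), 431--487.

\bibitem[IL]{IL} T. Ivey and S. Lafortune, \emph{Spectral stability analysis for periodic traveling wave solutions of NLS and CGL perturbations}, Physica D 237 (2008), 1750--1772.

\bibitem[JM]{JM} R. Johnson and J. Moser, \emph{The rotation number for almost periodic potentials}, Comm. Math. Phys. 84 (1982), 403--438.

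\bibitem[JMMP]{JMMP} C. K. R. T. Jones, R. Marangell, P. D. Miller and R. G. Plaza, \emph{On the stability analysis of periodic sine-Gordon traveling waves}, Physica D 251 (2013), 63--74.

\bibitem[K]{K} D. J. Kaup, \emph{Closure of the squared Zakharov--Shabat eigenstates}, J. Math. Anal. Appl. 54 (1976), 849--864.

\bibitem[LM]{LM} Y. Li and D. W. McLaughlin, \emph{Morse and Melnikov functions for NLS PDEs}, Comm. Math. Phys. 162 (1994), 175--214.

\bibitem[MS]{MS} V. B. Matveev and M. A. Salle, \emph{Darboux Transformations and Solitons}, Springer, 1991.

\bibitem[P]{P} D. E. Pelinovsky, \emph{Instability of double-periodic waves in the nonlinear Schr\"odinger equation}, Front. Phys. 9 (2021), 599146.

\bibitem[R]{R} G. Rowlands, \emph{On the stability of solutions of the non-linear Schr\"odinger equation}, J. Inst. Math. Appl. 13 (1974), 367--377.

\bibitem[UD]{UD} J. Upsal and B. Deconinck, \emph{Real Lax spectrum implies spectral stability}, Stud. Appl. Math. 145 (2020), 765--790.

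\bibitem[W]{W} G. B. Whitham, \emph{Linear and Nonlinear Waves}, Wiley, 1974.

\bibitem[ZS]{ZS} V. E. Zakharov and A. B. Shabat, \emph{Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media}, Soviet Phys. JETP 34 (1972), 62--69.

\end{thebibliography}

\end{document}
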